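\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sz}{\mathit{Sz}}
\newcommand{\rSz}{\widetilde{\mathit{Sz}}}
\newcommand{\Kinv}{\mathit{Kh}_{\mathrm{symp,inv}}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\title[Szab\'o homology and the Seidel--Smith fixed locus]{Szab\'o homology is the Floer cohomology of the Seidel--Smith fixed locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Szab\'o's combinatorial link homology is isomorphic, with its relative $\delta$-grading, to the fixed-point symplectic Khovanov cohomology of Seidel and Smith. This isomorphism was predicted by Sarkar, Seed, and Szab\'o. It yields a spectral sequence from the Szab\'o homology of any link to the Heegaard Floer homology of its branched double cover. The proof rests on a uniqueness theorem: with suitably twisted coefficients, a graded cube of resolutions is determined by its edges and squares.
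\end{abstract}
\maketitle

\section{Introduction}

Let $L\subset S^{3}$ be a link with diagram $D$, and let $\Sigma(L)$ be its branched double cover. We work over $\F=\Z/2\Z$. The Khovanov complex of $D$ has a map for each edge of the cube of resolutions. Floer theory supplies maps for the faces of higher dimension as well, by counting holomorphic polygons. We would like to know which of these counts can be replaced by diagrammatic rules like Khovanov's.

This question has been approached from several sides. P. Ozsv\'ath and Z. Szab\'o use polygon counts in \cite{OS} to build a spectral sequence from the Khovanov homology of $L$ to $\HF(Y(L))$, where
$$
Y(L)=-\Sigma(L)\,\#\,(S^{1}\times S^{2}).
$$
R. Lipshitz, P. Ozsv\'ath, and D. Thurston compute that spectral sequence with bordered Floer homology in \cite{LOT}, although not by a rule attached to each face. L. Roberts travels in the opposite direction in \cite{RobD}, carrying the algebra of the bordered theory over to Khovanov homology. His type $D$ structures have the formal properties of Floer invariants, but are not identified with any.

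Szab\'o gives an explicit rule for every face in \cite{Sz}. The resulting homology $\Sz(L)$ is a link invariant, graded by $\delta=h-q/2$, where $h$ and $q$ are Khovanov's two gradings. Szab\'o conjectured that it agrees with $\HF(Y(L))$, and C. Seed found agreement in a large number of examples \cite{Seed}. A. Saltz compared the two theories directly, using Heegaard diagrams with as few generators as possible, and found that these diagrams do not reproduce Szab\'o's rules \cite{Sal}.

A third theory comes from symplectic Khovanov cohomology. P. Seidel and I. Smith study an involution of the underlying symplectic manifold in \cite{SS}. By work of C. Manolescu \cite{Man}, its fixed locus is the complement of a divisor $\nabla$, the {\em anti-diagonal}, in a symmetric product of a punctured Heegaard surface. Floer cohomology in the fixed locus is a $\Z$-graded link invariant $\Kinv(L)$. Restoring the discs which cross $\nabla$ gives a spectral sequence from $\Kinv(L)$ to $\HF(Y(L))$, studied by E. Tweedy \cite{Tw}, who asked how this grading compares with Szab\'o's. S. Sarkar, Seed, and Szab\'o conjecture in \cite{SSS} that Szab\'o's spectral sequence is the localization spectral sequence of the involution. In particular, it should end at $\Kinv(L)$.

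In this paper we prove that it does. We will not match polygons with Szab\'o's configurations one at a time. Instead, we put a variable $t_{p}$ on each edge of $D$, and replace the group at each vertex of the cube by the Koszul complex on the elements $1+\prod_{p\in C}t_{p}$, one for each circle $C$. Both theories extend to these coefficients. A chain map between the Koszul complexes at the ends of an $\ell$-dimensional face is null-homotopic if its $\delta$-degree is less than $\ell/2$. Since a differential has degree $1$, there is no freedom left on faces of dimension three or more.

One kind of square does carry information. Let $D$ be the two-crossing diagram of the two-component unlink, with $t_{1},t_{3}$ on the lower component and $t_{2},t_{4}$ on the upper one. The two middle resolutions contain circles of weights $s=t_{1}t_{2}$ and $s'=t_{2}t_{3}$. Where $s,s'\neq1$ we can cancel these resolutions. What remains is a single map, multiplication by a function $\varphi$ on the torus $t_{1}t_{2}t_{3}t_{4}=1$. The edge maps determine the poles of $\varphi$, and the map along the diagonal adds a regular function. In Floer theory $\varphi$ must vanish along $t_{1}=t_{3}$ for topological reasons, and this forces
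$$
\varphi=\frac{1}{1+s}+\frac{1}{1+s'}.
$$
Szab\'o's rule produces the same function. We will see that nothing else needs to be compared.

\begin{thm}\label{thm:main}
For every link $L$ there is an isomorphism of relatively $\Z$-graded vector spaces $\Sz(L)\cong\Kinv(L)$.
\end{thm}

Our orientation conventions are fixed in section \ref{sec:floer}. The proof also locates Szab\'o's differential $d_{\Sz}$ inside Heegaard Floer theory.

\begin{thm}\label{thm:chain}
Every link $L$ has a diagram whose Khovanov chain group carries a differential
$$
d_{\Sz}+d^{(3)}+d^{(5)}+\cdots,
$$
where $d^{(j)}$ raises $\delta$ by $j$ and raises $h$ by at least $2$, with the following properties.
\begin{enumerate}
\item The filtration by $h$ induces the Ozsv\'ath--Szab\'o spectral sequence converging to $\HF(Y(L))$.
\item The filtration by $\delta$ induces the anti-diagonal spectral sequence. In particular, there is a spectral sequence from $\Sz(L)$ to $\HF(Y(L))$.
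\end{enumerate}
\end{thm}

Write $\rSz(L)$ for the reduced theory, taken with any basepoint.

\begin{cor}\label{cor:rank}
For every link,
$$
\dim\rSz(L)\geq\dim\HF(\Sigma(L))\quad\text{and}\quad\dim\Sz(L)\geq2\dim\HF(\Sigma(L)).
$$
Both are equalities if the reduced Khovanov homology of $L$ lies in three consecutive $\delta$-gradings. If it lies in two, then the spectral sequences of Szab\'o and of Ozsv\'ath--Szab\'o are isomorphic from the Khovanov page onward.
\end{cor}

We identify the limit of the localization spectral sequence, but not its earlier pages, so that part of the conjecture in \cite{SSS} is not proved here. Nor do we claim that the maps $d^{(j)}$ can be removed in general.

{\bf Note:} The use of weights to cancel disconnected resolutions goes back to unpublished work of Baldwin, Ozsv\'ath, and Szab\'o. It was developed by Baldwin and Levine \cite{BL}, Kriz and Kriz \cite{KK}, and Roberts \cite{RobT}. Those papers work over fields. We keep the Laurent polynomial ring, so that the weights can be set equal to $1$ at the end.

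\section{The algebra from marked diagrams}\label{sec:algebra}

\subsection{Koszul complexes}

\begin{defn}
A {\em marked diagram} is a link diagram $D$ with a finite set $M$ of points away from the crossings, including at least one on each edge and on each crossingless component.
\end{defn}

Let $R=\F[t_{p}^{\pm1}:p\in M]$ be the group ring of $\Z^{M}$. For a subset $A$ of the diagram put $t_{A}=\prod_{p\in A\cap M}t_{p}$. A {\em point} of an ideal $I$ will mean a ring homomorphism $R/I\rightarrow\overline{\F}$. We will often use that the units in a Laurent polynomial ring over $\F$ are its monomials.

Suppose $D$ has $n$ crossings. For a resolution $u\in\{0,1\}^{n}$, let $h(u)$ be the sum of its entries and let $c(u)$ be its number of circles. Define
$$
K_{u}=R\otimes\Lambda^{*}\big(x_{C}: C\text{ a circle of }u\big),\qquad\partial_{u}=\sum_{C}(1+t_{C})\,x_{C},
$$
and give a product of $j$ of the $x_{C}$ the degree
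$$
\delta=j+\tfrac12\big(h(u)-c(u)\big).
$$
This is $h-q/2$ up to an overall shift. The elements $1+t_{C}$ form a regular sequence, generating an ideal $I_{u}$. Thus $K_{u}$ is a free resolution of $R/I_{u}$, and its cohomology is generated by $\mathbf{x}_{u}=\prod_{C}x_{C}$.

For a face $f=[u,v]$ of the cube, let $\ell(f)=h(v)-h(u)$. Let $G_{f}$ be the graph obtained by resolving the crossings at which $u$ and $v$ agree, and treating the others as vertices. Let $c(f)$ be its number of components. A square $[u,v]$ is a {\em ladybug} if its two surgery arcs have all their feet on one circle of $u$, and the feet alternate around that circle.

\begin{lemma}\label{lem:ext}
For a face $f=[u,v]$ of positive dimension, the module of homotopy classes of chain maps $K_{u}\rightarrow K_{v}$ of degree $1$ is isomorphic to
\begin{enumerate}
\item $R/(I_{u}+I_{v})$, if $f$ is an edge,
\item $R/I_{u}$, if $f$ is a ladybug, the class of a map being its coefficient from $\mathbf{x}_{u}$ to $\mathbf{x}_{v}$,
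\item zero, in every other case.
\end{enumerate}
\end{lemma}

\pf We may replace $K_{v}$ by $(R/I_{v})\,\mathbf{x}_{v}$. Then $\Hom(K_{u},K_{v})$ becomes the Koszul cochain complex of the elements $1+t_{C}$, for $C$ in $u$, over the Laurent polynomial ring $R/I_{v}$. Its $i$th term consists of maps of degree $i+\frac12(\ell(f)+c(v)-c(u))$.

Regard circles as vectors in $\Z^{M}$. A vector lies in the spans of the circles of both $u$ and $v$ exactly when it is constant on each component of $G_{f}$. So the circles of $u$ span a lattice of rank $c(u)-c(f)$ modulo the circles of $v$, and the ideal generated by the $1+t_{C}$ in $R/I_{v}$ has this height. The Koszul cohomology vanishes for $i<c(u)-c(f)$. It is therefore supported in degrees at least
$$
\tfrac12\big(\ell(f)+c(u)+c(v)\big)-c(f)\ \geq\ \tfrac12\ell(f).
$$
This proves (3) when $\ell(f)\geq3$. For a square the bound exceeds $1$ unless $c(u)=c(v)=c(f)$, which happens only for a ladybug. In that case $I_{u}=I_{v}$, and degree $1$ is the term $i=0$. For an edge which splits a circle, degree $1$ is again $i=0$, and $I_{u}\subset I_{v}$. For an edge which merges $C_{1}$ and $C_{2}$, it is $i=1$. Modulo $I_{v}$ the Koszul elements are then $1+t_{C_{1}}$, a unit multiple of it, and zeroes, so the first cohomology is $R/I_{u}$. $\Diamond$

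\subsection{Cubes}

\begin{defn}
A {\em cube} for $D$ is an $R$-linear differential $d=\sum_{u\leq v}d_{uv}$ of degree $1$ on $\bigoplus_{u}K_{u}$, with $d_{uv}:K_{u}\rightarrow K_{v}$ and $d_{uu}=\partial_{u}$. An {\em isomorphism} of cubes is a chain map of degree $0$ which has components only for $u\leq v$, and whose diagonal components are multiplications by monomials.
\end{defn}

Let $[u,v]$ be a ladybug with middle vertices $w$ and $w'$. The four feet cut the active circle into arcs $A_{1},\ldots,A_{4}$, in cyclic order. If we restore the two crossings, then $A_{1}\cup A_{3}$ and $A_{2}\cup A_{4}$ become two unknots, one lying over the other. We number the arcs so that $A_{1}\cup A_{3}$ is the {\em lower} one. We may assume that $C=A_{1}\cup A_{2}$ is a circle of $w$ and that $C'=A_{2}\cup A_{3}$ is a circle of $w'$. Put $s=t_{C}$ and $s'=t_{C'}$. These can be taken as two of the variables of the Laurent polynomial ring $R/I_{u}$.

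Let $\iota_{C}$ be contraction against $x_{C}$. Once $1+s$ is inverted, $\iota_{C}/(1+s)$ is a contracting homotopy for $K_{w}$, and similarly for $K_{w'}$. Cancelling these two complexes turns the square into the mapping cone of
\begin{equation}\label{eqn:Phi}
\Phi=d_{uv}+\frac{d_{wv}\,\iota_{C}\,d_{uw}}{1+s}+\frac{d_{w'v}\,\iota_{C'}\,d_{uw'}}{1+s'}.
\end{equation}
Let $\varphi$ be the coefficient of $\mathbf{x}_{v}$ in $\Phi(\mathbf{x}_{u})$, taken modulo $I_{u}$. The circles of $u$ and $v$ carry the same marks, so we may identify $K_{u}$ with $K_{v}$, and then $\Phi$ is homotopic to multiplication by $\varphi$. At a point of $I_{u}$ with $s,s'\neq1$ the two maps are equal. Hence the square is acyclic at such a point exactly when $\varphi\neq0$ there.

\begin{defn}\label{def:adm}
A cube is {\em admissible} if
\begin{enumerate}
\item[(A1)] for each edge $[u,v]$, the map $d_{uv}$ is non-zero at every point of $I_{u}+I_{v}$, and
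\item[(A2)] for each ladybug $[u,v]$ and each point of $I_{u}$ with $s,s'\neq1$, the square is acyclic if and only if $s\neq s'$.
\end{enumerate}
\end{defn}

Null-homotopic maps vanish modulo $I_{u}+I_{v}$. Thus (A1) implies that $d_{uv}$ generates the module in lemma \ref{lem:ext}(1). Both conditions are preserved by isomorphisms.

\section{Szab\'o's complex with weights}\label{sec:szabo}

We recall what we need from \cite{Sz}. A {\em configuration} $\mathcal{C}$ is a collection of disjoint circles in $S^{2}$ together with disjoint oriented surgery arcs. Szab\'o assigns to it a map $F_{\mathcal{C}}$ from the exterior algebra on the starting circles to the exterior algebra on the circles obtained by surgery. Orienting the arc at each crossing of $D$ turns every face into a configuration, and $d_{\Sz}$ is the sum of the corresponding maps. Call a starting circle a {\em leaf} if it contains exactly one endpoint of an arc.

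\begin{enumerate}
\item[(S1)] $F_{\mathcal{C}}$ is invariant under orientation preserving diffeomorphisms of $S^{2}$. It acts as the identity on circles which meet no arc, and it vanishes if the rest of the configuration is disconnected. For a single arc it is Khovanov's map.
\item[(S2)] The sum of the maps over all faces of any configuration is a differential of $\delta$-degree $1$.
\item[(S3)] Suppose $\mathcal{C}$ has a leaf and at least two arcs, and $F_{\mathcal{C}}\neq0$. Then $\mathcal{C}$ is of Szab\'o's type $E$, since his other four families have no leaves. That is, it has a central starting circle which meets every arc, and a central ending circle which meets every dual arc. On the active circles, the only non-zero entry of $F_{\mathcal{C}}$ takes the product of the non-central starting circles to the central ending circle.
\item[(S4)] A configuration in which each arc joins its own leaf to one central circle contributes exactly when the arcs all point toward the center or all point away from it.
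\item[(S5)] For a ladybug $F_{\mathcal{C}}$ is either the identity or zero (his types 8 and 16). Reversing one arc exchanges the two cases.
\end{enumerate}

Beside each mark $p$ draw a small circle $O_{p}$, with an arc pointing from $O_{p}$ to $p$. For a face $[u,v]$ and a subset $Q\subset M$, let $\mathcal{C}(u,v,Q)$ be the configuration of the face together with these circles and arcs for $p\in Q$. Define
$$
X^{Q}_{uv}(a)=F_{\mathcal{C}(u,v,Q)}\Big(a\prod_{p\in Q}x_{O_{p}}\Big),
$$
with $X^{\emptyset}_{uu}=0$. Let $X^{Q}=\sum_{u\leq v}X^{Q}_{uv}$, and put
\begin{equation}\label{eqn:twisted}
d=\sum_{Q\subset M}\ \prod_{p\in Q}(1+t_{p})\ X^{Q}.
\end{equation}
Setting every $t_{p}=1$ leaves $X^{\emptyset}=d_{\Sz}$. For a single mark, $X^{\{p\}}$ is a version of the basepoint map in \cite{Seed}.

Let $D^{\dagger}$ be the diagram obtained by rotating $L$ through $\pi$ about a line in the plane of projection. It has the same resolutions and marks as $D$, and the roles of upper and lower strands are exchanged.

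\begin{prop}\label{prop:szabo}
Equation (\ref{eqn:twisted}) defines a cube. Applied to one of the diagrams $D$ and $D^{\dagger}$, it gives an admissible cube for $D$.
\end{prop}

\pf If $p\in Q$, then (S1) and (S3) show that
\begin{enumerate}
\item[$(*)$] $X^{Q}$ kills every monomial containing the circle through $p$, and every monomial in its image contains the circle through $p$.
\end{enumerate}
Thus $X^{Q'}X^{Q''}=0$ whenever $Q'$ meets $Q''$. Applying (S2) to $\mathcal{C}(u,v,Q)$ gives $\sum X^{Q'}X^{Q''}=0$, where the sum is over the decompositions $Q=Q'\sqcup Q''$. Together these imply $d^{2}=0$. Each extra circle $O_{p}$, labelled $x_{O_{p}}$, raises the degree of the input by $\frac12$, and its arc raises the degree of the output by $\frac12$. So $d$ has degree $1$. By (S1) and (S4), $X^{Q}_{uu}$ is multiplication by $x_{C}$ if $Q$ is a non-empty set of marks on one circle $C$, and is zero otherwise. Summing over $Q$ gives $d_{uu}=\partial_{u}$.

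By $(*)$, only $Q=\emptyset$ contributes to the image of $\mathbf{x}_{u}$, or to the coefficient of the monomial $1$ in any image. So a split takes $\mathbf{x}_{u}$ to $\mathbf{x}_{v}$, and a merge has coefficient $1$ from $1$ to $1$. This proves (A1).

We now evaluate (\ref{eqn:Phi}) on $\mathbf{x}_{u}$ for a ladybug. The first term contributes $0$ or $1$, as prescribed by (S5). In the second term, $\iota_{C}d_{uw}\mathbf{x}_{u}$ is the product of all the circles of $w$ except $C$. Only subsets $Q\subset C$ act on it. By (S4), all such subsets contribute if the merging arc points toward $C$, and only the empty set contributes otherwise. The second term is thus $s/(1+s)$ or $1/(1+s)$, and these differ by $1$. The third term is similar. Hence
$$
\varphi=\frac{1}{1+s}+\frac{1}{1+s'}+\epsilon,\qquad\epsilon\in\F.
$$
Reversing one arc changes the first term and exactly one of the other two, each by $1$. So $\epsilon$ does not depend on the orientations of the arcs.

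If $\epsilon=0$, then $\varphi$ vanishes where $t_{A_{1}}=t_{A_{3}}$. If $\epsilon=1$, it vanishes where $ss'=1$, that is, where $t_{A_{2}}=t_{A_{4}}$. The locus where the square fails to be acyclic therefore singles out either the lower or the upper unknot. There is only one unoriented ladybug configuration up to orientation preserving diffeomorphism of $S^{2}$, and such a diffeomorphism respects upper and lower strands. By (S1), the same choice is made for every ladybug in every diagram. If it is the lower unknot, we use $D$. Otherwise we use $D^{\dagger}$. $\Diamond$

We call this admissible cube the {\em Szab\'o cube} of $D$. For each of its ladybugs, $(1+s)(1+s')\varphi=s+s'$.

\section{Uniqueness of admissible cubes}\label{sec:unique}

Orient the edges of $D$ as the boundary of the black regions in a checkerboard coloring. Every circle of every resolution is then coherently oriented. Insert bivalent vertices between consecutive marks, so that the edges of each graph $G_{f}$ correspond to the marks. This gives $H_{1}(G_{f})\subset\Z^{M}$, with free quotient
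$$
\Gamma_{f}=\Z^{M}/H_{1}(G_{f}).
$$
For an edge $e=[u,v]$ we have $\F[\Gamma_{e}]=R/(I_{u}+I_{v})$. When $f$ is a face of $f'$ there is a quotient map $\Gamma_{f}\rightarrow\Gamma_{f'}$.

\begin{lemma}[Normalization]\label{lem:normal}
Suppose that elements $m_{uv}\in\Gamma_{[u,v]}$ are given for the edges of the cube, and that $m_{uw}+m_{wv}=m_{uw'}+m_{w'v}$ in $\Gamma_{[u,v]}$ for every square $[u,v]$. Then there are $g_{u}\in\Z^{M}$ with $m_{uv}=g_{v}-g_{u}$ in $\Gamma_{[u,v]}$ for every edge.
\end{lemma}

This is a statement about planar graphs, and we prove it in appendix \ref{sec:appendix}.

\begin{thm}\label{thm:unique}
Every admissible cube for $D$ is isomorphic to the Szab\'o cube.
\end{thm}

\pf Let $d$ be the Szab\'o cube and let $d'$ be admissible. On each edge, $d_{uv}$ and $d'_{uv}$ both generate the module in lemma \ref{lem:ext}(1). So $d'_{uv}$ is homotopic to $t^{m_{uv}}d_{uv}$ for a unique $m_{uv}\in\Gamma_{[u,v]}$. For a square $f=[u,v]$, write $m_{1}=m_{uw}+m_{wv}$ and $m_{2}=m_{uw'}+m_{w'v}$. We first show that $m_{1}=m_{2}$ in $\Gamma_{f}$.

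{\bf Squares which are not ladybugs:} Over the domain $\F[\Gamma_{f}]$ the four vertex differentials vanish. So homotopic edge maps become equal, and the squares of edge maps commute, both for $d$ and for $d'$. The composite for $d$ is non-zero, because Khovanov's composite is non-zero for every square except a ladybug. Hence $t^{m_{1}}=t^{m_{2}}$.

{\bf Ladybugs:} Let $N=(1+s)(1+s')\varphi'\in R/I_{u}$, where $\varphi'$ is computed from $d'$. Modulo $I_{w}=I_{u}+(1+s)$, only the middle term of (\ref{eqn:Phi}) contributes to $N$. The differentials at $u$, $w$, and $v$ vanish modulo $I_{w}$, so this term depends only on the homotopy classes of the edge maps. Comparing with $d$, and repeating the argument for $w'$, we find
\begin{equation}\label{eqn:residues}
N\equiv t^{m_{1}}(1+s')\pmod{I_{w}},\qquad N\equiv t^{m_{2}}(1+s)\pmod{I_{w'}}.
\end{equation}
By (A2) and unique factorization,
$$
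N=\mu\,(s+s')^{k}(1+s)^{i}(1+s')^{j}
$$
for a monomial $\mu$. The congruences (\ref{eqn:residues}) force $i=j=0$ and $k=1$. They then say that $\mu\equiv t^{m_{1}}$ modulo $I_{w}$ and $\mu\equiv t^{m_{2}}$ modulo $I_{w'}$. Hence $m_{1}=m_{2}$ in $\Gamma_{f}$. Moreover, if the four elements $m$ of this square vanish, then $\mu$ is a power of $s$ and also a power of $s'$. In that case $\mu=1$ and $\varphi'=\varphi$.

{\bf The isomorphism:} By lemma \ref{lem:normal} we can rescale the $K_{u}$ by monomials so that every $m_{uv}$ vanishes. Now suppose that $d'$ and $d$ agree on all faces of dimension less than $\ell$, where $\ell\geq1$. For a face $[u,v]$ of dimension $\ell$, the equations $d^{2}=(d')^{2}=0$ show that $d'_{uv}+d_{uv}$ is a chain map of degree $1$. It is null-homotopic. For an edge this holds because $m_{uv}=0$. For a ladybug its class is $\varphi'+\varphi=0$. For any other face it follows from lemma \ref{lem:ext}(3).

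Choose a null-homotopy of degree $0$ for each face of dimension $\ell$, and let $\eta$ be their sum. Conjugating $d'$ by $1+\eta$ leaves the smaller faces alone, and makes $d'$ agree with $d$ in dimension $\ell$. After $n$ steps the cubes are equal. $\Diamond$

\section{Matchings and Floer complexes}\label{sec:floer}

\subsection{The fixed locus}

We review the description of $\Kinv$ from \cite{Man,SS,Tw}; see also \cite{HLS,SSS}. Let $P(z)$ be a polynomial with $2m$ simple roots, and let
$$
S=\{(z,y)\in\C^{2}:y^{2}=P(z)\}.
$$
A {\em matching} $b$ is a set of $m$ disjoint arcs in $\C$ joining the roots in pairs. Its arcs lift to disjoint circles in $S$, whose product is a torus $T_{b}\subset\Sym^{m}(S)$. The anti-diagonal $\nabla$ consists of the divisors which contain $(z,y)+(z,-y)$ for some point of $S$. It is disjoint from every $T_{b}$.

Two matchings $a$ and $b$ form a bridge diagram of a link $L$, with $a$ passing over $b$. Joining the two ends of $S$ by a tube which carries the basepoint gives a Heegaard diagram for $\pm Y(L)$. We identify the plane of projection with $\C$ using the orientation for which the Floer complex below computes $\HF(Y(L))$. The other choice replaces $L$ by its mirror.

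Choose a Liouville form on $S$ which is invariant under the covering involution. The lifts of arcs are exact, since the involution reverses them. By \cite{Per}, products of disjoint exact curves are objects of a $\Z/2\Z$-graded Fukaya category $\A$ of $\Sym^{m}(S)$. Its morphism complexes $\hom(T,T')$ and compositions $\mu_{k}$ are the hat versions of the Heegaard Floer complexes and polygon maps. We need only finitely many objects, and we use the formalism of \cite{Sei} for perturbations and twisted complexes.

For polygons whose sides lie on tori of matchings, we take the almost complex structure to be standard, and the Hamiltonian term to be zero, near $\nabla$. This does not obstruct transversality, since the tori avoid $\nabla$. Such a polygon $\phi$ has $\nabla\cdot\phi\geq0$, with equality exactly when it misses $\nabla$.

Following \cite{Man}, consider
$$
\Omega=\prod_{i<j}(z_{i}-z_{j})\ \frac{dz_{1}}{y_{1}}\wedge\cdots\wedge\frac{dz_{m}}{y_{m}}.
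$$
This descends to a holomorphic $m$-form on $\Sym^{m}(S)$ with zero divisor $\nabla$. The covering involution preserves $\Omega^{2}$ and acts by $-1$ on $H_{1}(T_{b})$. So the phase of $\Omega^{2}$ along $T_{b}$ can be written $e^{2\pi i\theta_{b}}$ for a real function $\theta_{b}$, called a {\em grading} of $T_{b}$. A transverse intersection point $x$, regarded as a generator of $\hom(T_{a},T_{b})$, has
\begin{equation}\label{eqn:deg}
\deg x=\theta_{b}(x)-\theta_{a}(x)+\frac{1}{\pi}\sum_{i=1}^{m}\vartheta_{i},
\end{equation}
where the $\vartheta_{i}\in(0,\pi)$ are the counterclockwise angles in $S$ from the curves of $b$ to those of $a$. As a generator of $\hom(T_{b},T_{a})$ it has degree $m-\deg x$.

By the index formula, a polygon $\phi$ contributes to $\mu_{k}$ in degree
\begin{equation}\label{eqn:index}
2-k+2\,\nabla\cdot\phi.
\end{equation}
Keeping only the terms with $\nabla\cdot\phi=0$ gives a $\Z$-graded category $\A_{0}$, with morphism complexes $\hom_{0}$. The Seidel--Smith invariant is
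$$
\Kinv(L)=H^{*}\hom_{0}(T_{a},T_{b}).
$$
Filtering $\hom(T_{a},T_{b})$ by degree gives the anti-diagonal spectral sequence.

\subsection{Weights}

Index the arcs of $a$ by a set $M$. The cover $S\rightarrow\C$ is trivial over the complement of these arcs. Choose one of the two sheets, and orient the lifts $\alpha_{p}$ of the arcs as its boundary. Then $R=\F[\Z^{M}]$ is the group ring of $H_{1}(T_{a})$. Weighting each polygon by its side on $T_{a}$ defines an $A_{\infty}$-module $\hom(T_{a},-\,;R)$ over $\A$, and likewise over $\A_{0}$.

The complex $\hom(T_{a},T_{b};R)$ is a Heegaard Floer complex with twisted coefficients in the sense of \cite{OSprop}. Up to rescaling the generators, it depends only on the weights of the periodic domains. Their boundaries on $T_{a}$ are the classes $\sum n_{p}\alpha_{p}$ which have intersection number zero with every curve of $b$. Consider an arc of $b$ joining the ends of arcs $p$ and $p'$ of $a$. If it crosses no arc of $a$, it imposes the condition $n_{p}=n_{p'}$. If it has a single crossing, with the arc $p''$, it imposes
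$$
n_{p}+n_{p'}=2n_{p''}.
$$
Thus the periodic domains are the integral Fox colorings. When $L$ is an unlink with $c$ components, $Y(L)=\#^{c}(S^{1}\times S^{2})$. The connected sum formula then gives a homotopy equivalence, respecting the Maslov grading, between $\hom(T_{a},T_{b};R)$ and the Koszul complex on the elements $1+t^{\gamma}$, where $\gamma$ runs over a basis of colorings.

\begin{lemma}\label{lem:planar}
Suppose that $a$ and $b$ meet only at their endpoints, and together form $c$ circles. Then $\hom(T_{a},T_{b})$ has $2^{c}$ generators and zero differential. On these generators, $\deg$ differs from the negative of the Maslov grading by a constant.
\end{lemma}

\pf A generator selects every other branch point along each circle. So there are $2^{c}$ generators, which is the dimension of $\HF(\#^{c}(S^{1}\times S^{2}))$.

Isotope the arcs so that the circles are smooth. Then all the angles $\vartheta_{i}$ equal $\pi/2$. Let $x$ and $x'$ be generators which differ on just one circle $C$. Suppose $C$ passes through $2k$ branch points and encloses $2r$ others. Join $x$ to $x'$ in $T_{a}$ and return in $T_{b}$, so that the $k$ moving points together go once around $C$ counterclockwise. By (\ref{eqn:deg}), $\pm(\deg x-\deg x')$ is the total change in the phase of $\Omega^{2}$ along these two paths, measured in full turns. The contributions are as follows.
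\begin{enumerate}
\item The factors $(z_{i}-z_{j})^{2}$ for two moving points give $k-1$.
\item The same factors for a moving point and an enclosed point give $2r$.
\item The factors $dz_{i}^{2}$ give $2$.
\item The factors $1/P(z_{i})$ give $-2r$ from the enclosed roots, and $-k$ from the $2k$ roots on $C$.
\end{enumerate}
The total is $1$. Consequently any two generators differ in degree by at most $c$.

Now localize the weighted complex at the point $t_{p}=1$. It is a minimal complex, so it is isomorphic to the Koszul complex on a regular sequence of length $c$. That complex and its dual are exact except at one end. Therefore every generator other than the bottom one has non-zero differential, and every generator other than the top one occurs in the differential of another. So each generator lies on a chain of $c$ non-zero matrix entries running from the top Maslov grading to the bottom. Each entry raises $\deg$ by at least $1$, by (\ref{eqn:index}). Each must then raise it by exactly $1$. $\Diamond$

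We write $\Theta$ for the generator of top Maslov grading, which is the generator of lowest degree.

{\bf Remark:} We use the link invariance of $\Kinv$ from \cite{SS}. It is formulated there for closed braids, and in \cite{Tw,HLS} for plats and bridge diagrams. The first version suffices for us. Adding marks stabilizes the bridge diagram of the next section. So by stable equivalence of bridge presentations \cite{Bir}, we can arrange that it differs from the bridge diagram of a closed braid by isotopies and handleslides. If $b$ and $b'$ differ by a handleslide, lemma \ref{lem:planar} applies with $c=m$. The tori can then be graded so that the morphisms in both directions lie in degrees $0,\ldots,m$. The degree $0$ parts of the handleslide isomorphisms in $\A$ are thus isomorphisms in $\A_{0}$.

\section{The cube for a bridge diagram}\label{sec:cube}

\subsection{The matchings}

Project a regular tetrahedron radially to the sphere, and then stereographically to the plane from the center of a face. We obtain a planar graph with a central vertex, three spokes, and three outer edges. It has three perfect matchings, each consisting of a spoke and an outer edge. Any two of them form an embedded quadrilateral.

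Let $D$ be a marked diagram for $L$. Put a small copy of this graph at each crossing, so that two of its matchings are the $0$- and $1$-smoothings, and the spoke of the third is the overstrand. Call the third matching $\infty$. On the rest of $D$, place a short arc between each pair of consecutive marks. Let $a$ consist of the remaining pieces of $D$, one for each mark. For $u\in\{0,1,\infty\}^{n}$, let $b^{u}$ consist of the short arcs and the local matchings selected by $u$. We write $T_{u}$ for its torus, and $T_{\infty}$ when every entry is $\infty$.

For $u\in\{0,1\}^{n}$, the matchings $a$ and $b^{u}$ meet only at their endpoints and form the resolution $u$. The outer edge of an $\infty$ matching passes once under the arc of $a$ which ends at the central vertex. So in general $(a,b^{u})$ presents the partial resolution of $D$ which retains the crossings labelled $\infty$. Heegaard multi-diagrams with this minimal number of generators were considered in \cite{Sal}.

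When two matchings $b^{u}$ and $b^{v}$ share an arc, we push one copy slightly off the other. Then lemma \ref{lem:planar} applies to them, and gives a generator $\Theta_{uv}\in\hom(T_{u},T_{v})$.

\begin{prop}[Ozsv\'ath--Szab\'o]\label{prop:OS}
There is a twisted complex
$$
\T=\Big(\bigoplus_{u\in\{0,1\}^{n}}T_{u},\ \sum_{u<v}\xi_{uv}\Big)
$$
over $\A$, with $\xi_{uv}=\Theta_{uv}$ on the edges, such that
\begin{enumerate}
\item each face of $\T$ is isomorphic to the torus which has $\infty$ at the crossings of that face, and in particular $\T\cong T_{\infty}$,
\item for an edge, the three morphisms in the resulting exact triangle are the generators $\Theta$,
\item filtering $\hom(T_{a},\T)$ by $h$ gives the Ozsv\'ath--Szab\'o spectral sequence for $Y(L)$.
\end{enumerate}
\end{prop}

\pf This is the link surgeries theorem of \cite[\S4]{OS}, applied as in \cite[\S6]{OS}. Its proof shows that the top generators form a twisted complex on the curve systems indexed by $\{0,1,\infty\}^{n}$, and that the three-term complexes in each coordinate direction are acyclic when paired with any curve system. This gives (1) and (2) for their curves; compare \cite{LOT}.

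Their curve systems differ from ours by handleslides. Indeed, the preimage of a disc around one of our graphs is a torus with two boundary circles, and each local matching lifts to two parallel curves separating these circles. Slide one curve over the other to make it parallel to a fixed boundary circle. After further slides over that curve, the three remaining curves are the standard triad in a once-punctured torus.

Handleslides are isomorphisms in $\A$ which take top generators to top generators. Replacing the objects of a one-sided twisted complex by isomorphic objects produces an isomorphic twisted complex, compatibly with its faces. The new edge morphisms are cohomologous to the $\Theta_{uv}$, and hence equal to them, since these morphism complexes have zero differential. $\Diamond$

\subsection{Degrees}

We must show that the isomorphism $\T\cong T_{\infty}$ survives the removal of $\nabla$.

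\begin{lemma}\label{lem:degrees}
The tori $T_{u}$ can be graded so that $\deg\Theta_{uv}$ is the number of coordinates in which $(u_{i},v_{i})$ is $(0,1)$, $(0,\infty)$, or $(\infty,1)$.
\end{lemma}

\pf All these tori lie over a fixed union of disjoint discs, one around each tetrahedral graph and one around each short arc. There $\Omega^{2}$ is the product of the analogous forms for the individual discs with a nowhere zero function. That function is pulled back from a product of symmetric powers of discs, so it has a logarithm. Degrees are therefore sums of local contributions. A disc in which the two matchings agree contributes $0$ to $\deg\Theta$. So we need only consider a single tetrahedral graph, with $m=2$.

Write $e_{ij}$ for the degree of $\Theta_{ij}$, where $i\neq j$ lie in $\{0,1,\infty\}$. By lemma \ref{lem:planar} the other generator has degree $e_{ij}+1$, and so $e_{ij}+e_{ji}=1$ by duality. The sum
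$$
E=e_{\infty0}+e_{01}+e_{1\infty}
$$
does not depend on the gradings. We can arrange that $e_{\infty0}=0$ and $e_{01}=1$, so it is enough to prove that $E=1$.

The three generators form an exact triangle in $\A$. Hence $E$ is odd, and their triple Massey product contains the identity of $T_{\infty}$. The indeterminacy of that product lies in positive degrees, since $e_{ij}+e_{ji}=1$. So $\mu_{3}(\Theta_{1\infty},\Theta_{01},\Theta_{\infty0})$ has a component of degree $0$, and (\ref{eqn:index}) gives $E\leq1$.

It remains to see that $E\geq0$. We add the three instances of (\ref{eqn:deg}). For the flat metric $|dz/y|$, the six edges of the tetrahedron lift to closed geodesics on the hexagonal torus. Thus each of the six angles is $\pi/3$ or $2\pi/3$, and together they contribute at least $2$. Moreover, the factors $dz_{i}/y_{i}$ have constant phase on each torus. So the terms $\theta$ contribute, up to sign, the winding number of $(z_{1}-z_{2})^{2}$ around a loop which joins the three generators through the three tori.

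The two intersection points of any two of the tori are the pair of ends of a spoke and the pair of ends of an outer edge, both taken from the third matching. By rotational symmetry, our three generators are all of the same kind. If they are spokes, one point of the loop stays at the center while the other goes around it, and the winding number is $\pm2$. If they are outer edges, the two points make a half twist, and it is $\pm1$. In either case $E\geq0$. $\Diamond$

With these gradings $\xi_{uv}$ has degree $1$ on an edge. On a face of dimension $\ell\geq2$ it has only components of odd degree at least $\ell$. Thus the edge morphisms alone define a twisted complex $\T_{0}$ over $\A_{0}$.

\begin{prop}\label{prop:triangle}
The isomorphism $T_{\infty}\rightarrow\T$ has no components of negative degree, and its degree $0$ part is an isomorphism $T_{\infty}\rightarrow\T_{0}$ over $\A_{0}$.
\end{prop}

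\pf By lemma \ref{lem:degrees}, all the morphism complexes between $T_{\infty}$ and $\T$, including their endomorphism complexes, lie in non-negative degrees. Let $\psi$ and $\psi'$ be cocycles representing the isomorphism and its inverse. The differential raises degree by at least $1$, composition does not lower degree, and their lowest order parts are the operations over $\A_{0}$. So the degree $0$ parts of $\psi$ and $\psi'$ are cocycles over $\A_{0}$. Each composite of $\psi$ and $\psi'$ is a unit plus a coboundary, and coboundaries have positive degree. Taking degree $0$ parts proves the proposition. $\Diamond$

\subsection{Admissibility}

For $u\in\{0,1\}^{n}$ the colorings of $(a,b^{u})$ have the circles of $u$ as a basis. So $\hom(T_{a},T_{u};R)$ is homotopy equivalent to $K_{u}$. By lemma \ref{lem:planar}, its differential is homogeneous of degree $1$, and the equivalence takes $\deg$ to $\delta$ up to a constant. Homological perturbation transfers the differential of $\hom(T_{a},\T;R)$ to a differential $\mathbf{d}$ on $\bigoplus K_{u}$. The resulting homotopy equivalence respects the faces of the cube and the filtration by degree.

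\begin{prop}\label{prop:floerAdm}
After one overall shift, $\deg=\delta$ on $\bigoplus K_{u}$, and
$$
\mathbf{d}=\mathbf{d}^{(1)}+\mathbf{d}^{(3)}+\mathbf{d}^{(5)}+\cdots,
$$
where $\mathbf{d}^{(j)}$ has degree $j$. The term $\mathbf{d}^{(1)}$ is an admissible cube. The other terms are supported on faces of dimension at least $2$.
\end{prop}

\pf Let $[u,v]$ be an edge. Composition with $\Theta_{uv}$ and composition with $\Theta_{vu}$ are the maps of the two-handle cobordisms which create or cancel a summand $S^{1}\times S^{2}$. Each cobordism has only one $\mathrm{Spin}^{c}$ structure which is torsion on both ends. So each map, with or without weights, lowers the Maslov grading by $\frac12$. By lemma \ref{lem:planar}, each is homogeneous for $\deg$. By (\ref{eqn:index}) and lemma \ref{lem:degrees}, their degrees are at least $1$ and at least $0$ respectively.

Without weights these are Khovanov's merge and split maps \cite[\S6]{OS}. The merge followed by the split is non-zero and lowers the Maslov grading by $1$, so it has degree $1$. Both inequalities are therefore equalities. Thus each edge map has degree $1$ for $\deg$, just as it does for $\delta$, and the two gradings agree on the whole cube up to a constant. All components of $\mathbf{d}$ have positive odd degree, and those on vertices and edges have degree $1$. In particular $\mathbf{d}^{(1)}$ is a cube.

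To prove (A1), suppose that the two ends of an edge have $c$ and $c+1$ circles, and specialize to a point of $I_{u}+I_{v}$. Both vertex differentials vanish. If the edge map vanished too, its cone would have cohomology of dimension $3\cdot2^{c}$. But by proposition \ref{prop:OS} the cone is the weighted complex of an unlink with $c$ components, whose cohomology has dimension at most $2^{c}$.

To prove (A2), take a ladybug $[u,v]$ and a point of $I_{u}$ with $s,s'\neq1$. Cancelling the middle vertices for $\mathbf{d}$ leaves the cone of a map which is multiplication by $\varphi$ plus terms of higher degree. Those terms are nilpotent. So the square is acyclic for $\mathbf{d}$ if and only if it is acyclic for $\mathbf{d}^{(1)}$.

For $\mathbf{d}$, the square is the weighted complex of the unlink which retains these two crossings. A coloring of that diagram has values $n_{1},\ldots,n_{4}$ on $A_{1},\ldots,A_{4}$, subject to
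$$
n_{2}=n_{4},\qquad n_{1}+n_{3}=2n_{2}.
$$
So the circles of $u$, together with $A_{1}-A_{3}$, form a basis of colorings. At a point of $I_{u}$ the corresponding Koszul complex is acyclic exactly when $t_{A_{1}}\neq t_{A_{3}}$. This is the condition $s\neq s'$. $\Diamond$

\section{Comparison of the two theories}\label{sec:proofs}

{\bf Proof of theorems \ref{thm:main} and \ref{thm:chain}:} By proposition \ref{prop:floerAdm} and theorem \ref{thm:unique}, the cube $\mathbf{d}^{(1)}$ is isomorphic to the Szab\'o cube. Conjugate $\mathbf{d}$ by this isomorphism, and then set every $t_{p}=1$. We obtain a differential
$$
d_{\Sz}+d^{(3)}+d^{(5)}+\cdots
$$
on the Khovanov chain group of $D$ or $D^{\dagger}$, both of which are diagrams of $L$. The isomorphism has degree $0$ and is triangular, so $d^{(j)}$ raises $\delta$ by $j$ and $h$ by at least $2$.

This complex is equivalent to $\hom(T_{a},\T)$ with respect to both filtrations. Part (1) of theorem \ref{thm:chain} now follows from proposition \ref{prop:OS}(3). By proposition \ref{prop:triangle}, there is a chain map $\hom(T_{a},T_{\infty})\rightarrow\hom(T_{a},\T)$ which respects the filtration by degree and is a quasi-isomorphism on associated graded complexes. This proves part (2). On the first page it gives the graded isomorphisms
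$$
\Kinv(L)=H^{*}\hom_{0}(T_{a},T_{\infty})\cong H^{*}\hom_{0}(T_{a},\T_{0})\cong\Sz(L).\qquad\Diamond
$$

{\bf Proof of corollary \ref{cor:rank}:} The unreduced inequality is immediate from theorem \ref{thm:chain}. For the reduced one, let the basepoint be a mark $p$. Keep the variable $t=t_{p}$ and set the others equal to $1$. The Szab\'o cube becomes the complex
\begin{equation}\label{eqn:reduced}
d_{\Sz}+(1+t)X^{\{p\}}
\end{equation}
over $\F[t^{\pm1}]$. Szab\'o's reduced complex is spanned over $\F$ by the monomials containing the circle through $p$. By $(*)$, it is a subcomplex of (\ref{eqn:reduced}). The inclusion is a quasi-isomorphism at every vertex, so (\ref{eqn:reduced}) has cohomology $\rSz(L)$.

The sphere in the summand $S^{1}\times S^{2}$ of $Y(L)$ corresponds to the constant coloring, which has weight $t$. By the connected sum formula, $\mathbf{d}$ has cohomology $\HF(-\Sigma(L))$ with these coefficients. We obtain a spectral sequence from $\rSz(L)$ to $\HF(-\Sigma(L))$ whose differentials raise $\delta$ by at least $3$. This proves the reduced inequality.

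In each $\delta$-grading, $\rSz(L)$ is a subquotient of reduced Khovanov homology. If the latter lies in three consecutive gradings, the spectral sequence collapses. The long exact sequence for multiplication by $1+t$ on (\ref{eqn:reduced}) gives $\dim\Sz(L)\leq2\dim\rSz(L)$, so the unreduced inequality is then an equality as well.

Finally, cancel Khovanov's differential in the complex of theorem \ref{thm:chain}. The differential induced on Khovanov homology is the one induced by $d_{\Sz}$, plus terms which raise $\delta$ by at least $3$. If reduced Khovanov homology lies in two consecutive gradings, then the unreduced homology lies in three, and these terms vanish. The two $h$-filtered complexes are then equal. $\Diamond$

\section{Examples}\label{sec:examples}

{\bf Example 1:} Suppose that $\det L\neq0$. Then Szab\'o's complex can be replaced by a spanning tree complex of the kind studied in \cite{KK}. Let $k$ be the field of rational functions in all the variables except one, $t_{p}$, and use the coefficients $k[t_{p}^{\pm1}]$.

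The only colorings of $(a,b^{\infty})$ are the constant ones. So $\hom_{0}(T_{a},T_{\infty})$ with these coefficients depends only on the product $t_{M}$ of all the weights. By proposition \ref{prop:triangle}, theorem \ref{thm:unique}, and the calculation for (\ref{eqn:reduced}), the Szab\'o cube then has cohomology $\rSz(L)\otimes k$.

On the other hand, $K_{u}$ is now contractible when $c(u)>1$, and is a resolution of $k$ when $c(u)=1$. Cancellation leaves one generator for each connected resolution $u$, in degree $\frac12(h(u)+1)$. A differential of degree $1$ can only join the ends of a ladybug. Hence $\rSz(L)\otimes k$ is the cohomology of
$$
u\ \longmapsto\sum_{[u,v]\text{ a ladybug}}\Big(\frac{1}{1+s}+\frac{1}{1+s'}\Big)\,v,\qquad t_{M}=1.
$$
Szab\'o's configurations of dimension greater than two have disappeared from the answer. For the standard diagram of the left-handed trefoil there are three connected resolutions, all with the same $h$. So $\rSz$ has dimension $3$, and $\Kinv$ has dimension $6$.

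{\bf Example 2:} The reduced Khovanov homology of the torus knot $T(3,5)$ has dimension $7$ and lies in two consecutive $\delta$-gradings. The branched double cover is the Poincar\'e sphere, for which $\HF$ has dimension $1$. By corollary \ref{cor:rank}, the spectral sequences of Szab\'o and of Ozsv\'ath--Szab\'o agree page by page, and both reduce a group of dimension $14$ to one of dimension $2$. By theorem \ref{thm:main}, all of this cancellation already takes place in the complement of $\nabla$.

\appendix
\section{Proof of the normalization lemma}\label{sec:appendix}

{\bf Proof of lemma \ref{lem:normal}:} Suppose that each face of $[0,1]^{n}$ is assigned an abelian group, with compatible maps from smaller faces to larger ones. Such a system has a cellular cochain complex. The lemma asserts that $H^{1}$ vanishes for the system $\Gamma$. Since $\Z^{M}=C_{1}(G_{f})$, there is an exact sequence of systems
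$$
0\longrightarrow\Gamma_{f}\longrightarrow C_{0}(G_{f})\longrightarrow H_{0}(G_{f})\longrightarrow0.
$$
The middle system is a direct sum. Each bivalent vertex between two marks contributes a constant copy of $\Z$. Each crossing contributes the pullback, along the corresponding coordinate, of the system $\Z^{2}\rightarrow\Z\leftarrow\Z^{2}$ on an interval, in which both maps are onto. All these summands have $H^{1}=0$. It therefore suffices to show that $H^{0}(C_{0})\rightarrow H^{0}(H_{0})$ is onto.

An element of $H^{0}(H_{0})$ assigns an integer to each circle of each resolution. The integer is unaffected by changing a crossing which the circle does not visit, so we may call it $\nu(C)$. When $C$ splits into $C_{1}$ and $C_{2}$ we have $\nu(C)=\nu(C_{1})+\nu(C_{2})$. We will find integers $\omega_{p}$ with
\begin{equation}\label{eqn:omega}
\nu(C)=\sum_{p\in C}\omega_{p}
\end{equation}
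for every circle. Placing $\omega_{p}$ at the initial vertex of the edge $p$ then gives the required element of $H^{0}(C_{0})$.

We can treat the connected components of the diagram separately, so assume that its underlying graph $G\subset S^{2}$ is connected. Suppose that a set $Z$ of edges is a union of circles in some resolution. The sum $\nu(Z)$ of the values on these circles does not depend on the resolution. Indeed, the smoothing is forced at a crossing where $Z$ has exactly two ends, and changing any other crossing preserves the sum.

The boundaries of the regions of $G$ are circles of resolutions. They generate $H_{1}(G)$, with the single relation that the black boundaries and the white boundaries have the same sum. The function $\nu$ respects this relation, since both sums give $\nu(G)$. So there is a homomorphism $\omega:H_{1}(G)\rightarrow\Z$ which agrees with $\nu$ on the boundaries of regions. It extends to $\Z^{M}$, because $H_{1}(G)$ is a direct summand.

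Let $C$ be a circle which visits no crossing twice, and consider the closed disc on its black side. The set of edges in this disc is the union of the boundaries of the black regions in it. It is also the union of $C$ and the boundaries of the white regions in it. Computing $\nu$ of this set in both ways gives $\nu(C)=\omega(C)$. Finally, a circle which visits a crossing twice splits when the smoothing there is changed. So (\ref{eqn:omega}) follows for all circles, by induction on the number of edges. $\Diamond$

\begin{thebibliography}{99}

\bibitem{BL} J. A. Baldwin and A. S. Levine, {\em A combinatorial spanning tree model for knot Floer homology}, arXiv:1105.5199.

\bibitem{Bir} J. S. Birman, {\em On the stable equivalence of plat representations of knots and links}, Canad. J. Math. 28 (1976).

\bibitem{HLS} K. Hendricks, R. Lipshitz, and S. Sarkar, {\em A flexible construction of equivariant Floer homology and applications}, J. Topol. 9 (2016); corrigendum, J. Topol. 13 (2020).

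\bibitem{KK} D. Kriz and I. Kriz, {\em A spanning tree cohomology theory for links}, arXiv:1109.0064.

\bibitem{LOT} R. Lipshitz, P. Ozsv\'ath, and D. Thurston, {\em Bordered Floer homology and the spectral sequence of a branched double cover I, II}, J. Topol. 7 (2014) and 9 (2016).

\bibitem{Man} C. Manolescu, {\em Nilpotent slices, Hilbert schemes, and the Jones polynomial}, Duke Math. J. 132 (2006).

\bibitem{OSprop} P. Ozsv\'ath and Z. Szab\'o, {\em Holomorphic disks and three-manifold invariants: properties and applications}, Ann. of Math. 159 (2004).

\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, {\em On the Heegaard Floer homology of branched double-covers}, Adv. Math. 194 (2005), 1--33.

\bibitem{Per} T. Perutz, {\em Hamiltonian handleslides for Heegaard Floer homology}, Proceedings of the G\"okova Geometry-Topology Conference 2007.

\bibitem{RobT} L. P. Roberts, {\em Totally twisted Khovanov homology}, Geom. Topol. 19 (2015).

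\bibitem{RobD} L. P. Roberts, {\em A type $D$ structure in Khovanov homology}, arXiv:1304.0463.

\bibitem{Sal} A. Saltz, {\em The Ozsv\'ath--Szab\'o spectral sequence and combinatorial link homology}, arXiv:1510.02819.

\bibitem{SSS} S. Sarkar, C. Seed, and Z. Szab\'o, {\em A perturbation of the geometric spectral sequence in Khovanov homology}, arXiv:1410.2877.

\bibitem{Seed} C. Seed, {\em Computations of Szab\'o's geometric spectral sequence in Khovanov homology}, arXiv:1110.0735.

\bibitem{Sei} P. Seidel, {\em Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{SS} P. Seidel and I. Smith, {\em Localization for involutions in Floer cohomology}, Geom. Funct. Anal. 20 (2010).

\bibitem{Sz} Z. Szab\'o, {\em A geometric spectral sequence in Khovanov homology}, arXiv:1010.4252.

\bibitem{Tw} E. Tweedy, {\em On the anti-diagonal filtration for the Heegaard Floer chain complex of a branched double-cover}, arXiv:1004.2476.

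\end{thebibliography}

\end{document}
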